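\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Db}{\overline{\mathbb{D}}}
\newcommand{\Pn}{\mathcal{P}_n}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
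\newtheorem{remark}[theorem]{Remark}

\title{A universal grid and a sharp noise threshold for electrical impedance tomography with resistor networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The data measured by $n$ electrodes on a planar body can be matched exactly by a resistor network, but a network is an abstract graph and does not say where in the body its nodes lie.
We prove that they lie on an explicit grid which does not depend on the conductivity.
For equally spaced electrodes on the disk, if the network is drawn as a rhombus tiling of the regular $2n$-gon, its potentials converge uniformly to the true interior potentials.
This holds for all critical well-connected graphs and all bounded measurable conductivities which are bounded below and constant near the boundary, so it recovers inclusions of arbitrary shape.
We also determine how much noise the method tolerates.
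Errors of size $e^{-cn}$ are harmless if $c>4\mathsf G/\pi$, where $\mathsf G$ is Catalan's constant, and can make the data incompatible with every planar network if $c<4\mathsf G/\pi$.
\end{abstract}

\section{Introduction}

Electrical impedance tomography (EIT) seeks the conductivity of a body from currents and voltages measured on its boundary.
In many applications the conductivity jumps across an unknown interface, and the object of interest is the shape of an inclusion.
Albuquerque, Laurain and Sturm \cite{ALS} approach this problem by shape optimization with finitely many point measurements.
Their shape derivative is valid for inclusions which are merely open, and they examine numerically how the reconstruction depends on the number of measurements and on the noise.
Two questions lie behind such experiments.
Which procedure recovers an arbitrary inclusion, without an initial guess, as the number of measurements grows?
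And how many measurements can be used at a given noise level?

For the {\it continuum model} in the plane, Astala and P\"aiv\"arinta \cite{AP} proved that the full Dirichlet-to-Neumann map determines a bounded measurable conductivity.
For finitely many electrodes there is an exact algebraic theory, due to Colin de Verdi\`ere, Gitler and Vertigan \cite{CdV,CGV} and to Curtis, Ingerman and Morrow \cite{CIM}.
It characterizes the response matrices of planar resistor networks by the signs of their minors, and it recovers the conductances of a {\it critical} network by finitely many rational operations; see also \cite{KW}.
Ingerman and Morrow \cite{IM} showed that continuum data satisfy the same sign conditions.

Borcea, Druskin and Guevara Vasquez \cite{BDG} built an inversion method on this theory; see the review \cite{BDGM}.
They fit a network to the data and read it as a finite volume scheme on an {\it optimal grid} computed for the homogeneous medium.
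The method rests on the premise that the correct grid is asymptotically independent of the unknown conductivity.
This was proved by Borcea, Druskin and Knizhnerman \cite{BDK} for sufficiently regular layered media.
For general planar conductivities the support in \cite{BDG,BDGM} is numerical, as is the study of noise in \cite{BGM}.
Convergence theorems for discrete harmonic functions, such as \cite{CS,BCLR}, do not settle the matter, since they start from information on the embedded network.
A fitted network comes with no embedding and no bounds on its conductances.

The main contribution of this paper is a proof of the premise for every bounded measurable conductivity and every critical well-connected graph, with equally spaced shunt electrodes (Theorem \ref{T:main}).
The grid is explicit: it is the rhombus tiling of the regular $2n$-gon associated with the graph.
Thus the physical position of a node is determined by combinatorics alone, and the conductivity is recovered in the true coordinates of the body.
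A second contribution is the exact exponential order of the admissible noise (Theorem \ref{T:noise}).
At noise level $\delta$ the method works with $n$ electrodes up to
\[
n\sim\frac{\pi}{4\mathsf G}\log\frac1\delta\approx 0.857\,\log\frac1\delta ,
\]
and in the worst case not beyond. The constant is the same for all conductivities.

The proof locates a node by evaluating there solutions of the form $e^{n\Phi+o(n)}$.
A discrete argument principle shows that the limiting exponent at the node satisfies the hypothesis of the Kowalski--S\l odkowski theorem \cite{KS}, and their argument makes it a holomorphic function of $\Phi$.
When $\Phi$ oscillates at the highest rate that the electrodes allow, the imaginary part of the exponent is forced by the graph, as for Thurston's height functions \cite{Th}.
Cauchy's formula then gives the position of the node.
A degree argument adapted from \cite{AP} carries this information from frequencies of order $n$ down to fixed frequencies.

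Section \ref{S:prel} collects facts on quasiregular maps and on networks.
Section \ref{S:eit} formulates the problem and proves the two theorems.
In Section \ref{S:rec} we deduce a reconstruction formula for conductivities and inclusions, and we indicate what remains open.
Three auxiliary lemmas are proved in the appendices.

\section{Preliminaries}\label{S:prel}

\subsection{Quasiregular maps and exponentially growing solutions}

Let $\D$ be the unit disk and $\T$ its boundary.
Throughout, $\sigma$ is measurable on $\C$ and
\begin{equation}\label{sigma}
0<\underline\sigma\le\sigma\le\overline\sigma<\infty,\qquad \sigma=1\ \text{ for } |z|\ge r_0,\quad\text{where } 0<r_0<1 .
\end{equation}
We put $\A=\{r_0<|z|<1/r_0\}$ and $a^*(z)=\overline{a(1/\bar z)}$.
Constants denoted by $C$ never depend on $n$ or on the network.

A solution $u$ of $\divv(\sigma\nabla u)=0$ in a disk has a stream function $v$, with $v_y=\sigma u_x$ and $v_x=-\sigma u_y$.
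We call $f=u+iv$ {\it $\sigma$-holomorphic}.
Equivalently, $f\in W^{1,2}_{\rm loc}$ and $\db f=\mu\,\overline{\partial f}$, where $\mu=(1-\sigma)/(1+\sigma)$.
These functions form a real vector space, and $\im(df\wedge dg)=0$ for any two of them.

We use the following standard facts \cite{AIM}.
A nonconstant $\sigma$-holomorphic function in $\D$ satisfies $\nabla u\ne0$ a.e.
It factors as $\F\circ h$, where $\F$ is holomorphic and $h$ is a $K$-quasiconformal self-map of $\D$ fixing $0$ and $1$, with $K$ depending only on $\underline\sigma,\overline\sigma$.
Extended by reflection, $h$ is conformal in $\A$.
Such maps $h$ form a compact family, bounded in $W^{1,2}(\D)$.

\begin{theorem}[{\cite[Sections 4--7]{AP}}]\label{T:AP}
For $k\in\C$ and $\alpha\in\T$ there is a unique $\sigma$-holomorphic function $f_{\alpha,k}(z)=\alpha e^{ikz}(1+O(1/z))$ on $\C$. It is continuous in $(\alpha,k,z)$ and has the following properties.
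\begin{itemize}
\item[(i)] $f_{\alpha,k}=\alpha e^{ik\varphi_{\alpha,k}}$, where $\varphi_{\alpha,k}=z+O(1/z)$ is a quasiconformal homeomorphism of $\C$, conformal for $|z|>r_0$. Moreover $\sup_{\alpha,z}|\varphi_{\alpha,k}(z)-z|\to0$ as $k\to\infty$.
\item[(ii)] $\re f_{\alpha,k}=\re(\alpha u_k)$, where the complex-valued function $u_k$ satisfies $\partial_{\bar k}u_k(z)=\tau(k)\overline{u_k(z)}$, with a bounded coefficient $\tau$ independent of $z$.
\end{itemize}
\end{theorem}

Here $f_{\alpha,k}/\alpha$ is the solution of \cite{AP} for the coefficient $\bar\alpha^2\mu$.
By uniqueness, $f_{\alpha,k}$ is real-linear in $\alpha$, $f_{\alpha,0}=\alpha$, and $-if_{i\alpha,k}$ is the corresponding solution for $1/\sigma$.
Koebe's theorem gives $|\varphi_{\alpha,k}(z)-z|\le3$.
The next lemma is proved in Appendix 2.

\begin{lemma}\label{L:dense}
The functions $\re f_{\alpha,k}|_\T$ span a dense subspace of $C(\T,\R)$.
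\end{lemma}

We also need a local counterpart of (i).

\begin{lemma}\label{L:avg}
Let $\phi_n$ be continuous and bounded in $W^{1,2}$ on an open set, with $\phi_n\to\phi$ uniformly. If each $e^{n\phi_n}$ is $\sigma$-holomorphic, then $\phi$ is holomorphic.
\end{lemma}
\begin{proof}
With $E_n=e^{-2in\im\phi_n}$ the equation reads $\db\phi_n=\mu E_n\,\db\bar\phi_n$. Hence
\[
\db\phi_n=\sum_{m\ge1}\mu^mE_n^m(\db\bar\phi_n-\db\phi_n)=\sum_{m\ge1}\mu^m\,\frac{\db(E_n^m)}{mn}.
\]
The last fractions are bounded in $L^2$ uniformly in $m,n$. They tend to $0$ as distributions, hence weakly in $L^2$. Since $\|\mu\|_\infty<1$, we get $\db\phi=0$.
\end{proof}

\subsection{Resistor networks on rhombus tilings}

Let $n\ge3$, let $p_j=e^{i\pi j/n}$ for $j\in\Z/2n$, and let $\Pn$ be the polygon with these vertices.
A {\it tiling} is an edge-to-edge decomposition of $\Pn$ into rhombi of side $\ell_n=2\sin(\pi/2n)$. It has $n(n-1)/2$ rhombi.
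Colour its vertices alternately black and white, with $p_0$ black.
We list the vertices of a rhombus $\diamond$ counterclockwise as $b_-,w_-,b_+,w_+$.
The black diagonals form a planar graph with boundary nodes $p_{2j}$.

Given conductances $\gamma_\diamond>0$, a {\it network solution} consists of a real potential $u$ on the black vertices and a real stream function $v$ on the white vertices such that
\begin{equation}\label{CR}
v(w_+)-v(w_-)=\gamma_\diamond\,\big(u(b_+)-u(b_-)\big)\quad\text{for every rhombus }\diamond .
\end{equation}
These are the laws of Ohm and Kirchhoff. Both $u$ and $v$ obey the maximum principle.
The {\it Cauchy data} are $y_j=u(p_j)$ for even $j$ and $y_j=v(p_j)$ for odd $j$.
The {\it response matrix} maps the voltages $(y_{2j})$ to the currents $(y_{2j+1}-y_{2j-1})$.
For a complex function $g$ we write $S_j(g)=\re g(p_j)$ for even $j$ and $S_j(g)=\im g(p_j)$ for odd $j$.

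The strands of the medial graph are the $n$ strips of rhombi joining opposite sides of $\Pn$, and any two of them cross exactly once.
This means that the graph is critical and well-connected.
Conversely, every such graph comes from a tiling \cite{El,KW}; the circular and pyramidal graphs of \cite{BDGM} are examples.
A {\it circular minor} of an $n\times n$ matrix $L$ is $\det(-L(P,Q))$, where the rows $P$ and the columns $Q$ are equally many nodes lying on disjoint arcs, listed in opposite senses of rotation.

\begin{theorem}[\cite{CdV,CGV,CIM}]\label{T:CIM}
The response matrix of any planar network with boundary nodes on the outer face has nonnegative circular minors.
For a fixed tiling, taking the response matrix is a bijection from positive conductances onto the symmetric matrices with zero row sums and positive circular minors.
\end{theorem}

We identify a network solution with a continuous map $F:\Pn\to\C$, in the spirit of \cite{BSST}.
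At the midpoint of an edge $[b,w]$ put $F=u(b)+iv(w)$.
The four midpoints of a rhombus span its {\it inner rectangle}, on which we extend $F$ affinely.
By \eqref{CR}, $F$ is there either constant or injective and orientation preserving.
At a vertex, let $F$ be the mean of its values at the midpoints of the incident edges, using only the two boundary edges at a boundary vertex.
Extend $F$ affinely to the remaining triangles.
The triangles at a given vertex form its {\it star}.
Then $\re F$ is constant on black stars, $\im F$ is constant on white stars, and $F$ depends linearly on $(u,v)$.
The following argument principle is proved in Appendix 1.

\begin{lemma}\label{L:arg}
Let $F,G$ be solutions of the same network.
\begin{itemize}
\item[(i)] If $F$ has a continuous logarithm on $\partial\Pn$, this logarithm extends to $\Pn$.
\item[(ii)] Suppose that $F,G$ have continuous logarithms on $\Pn$, and that $F(x)/G(x)$ is real at the midpoint $x$ of an edge. Then the curve $(\log F-\log G)(\partial\Pn)$ either passes through $\log F(x)-\log G(x)$ or has positive winding number about it.
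\end{itemize}
\end{lemma}

\begin{lemma}\label{L:stair}
For every compact set $\mathcal K\subset\{|\im\zeta|<\pi/2\}$ there are $\delta,C>0$ with the following property.
Let $\zeta_j\in\C$, $j\in\Z/2n$, satisfy $\zeta_{j+1}-\zeta_j\in\mathcal K$, and put $g(p_j)=e^{\zeta_j}$.
If the Cauchy data of $F$ satisfy $|y_j-S_j(g)|\le\delta|g(p_j)|$, then $F$ has a continuous logarithm on $\Pn$, and $|\log F-\zeta_j|\le C$ on the two boundary half-edges at $p_j$.
\end{lemma}
\begin{proof}
Suppose first that $y_j=S_j(g)$.
Then $F=\re X+i\im Y$ on $\partial\Pn$, with $X,Y$ continuous. On the half-edges at $p_j$, one of $X,Y$ equals $g(p_j)$ and the other lies in the segment $[g(p_{j-1}),g(p_{j+1})]$.
So $X$ has a continuous logarithm with $\log X=\zeta_j+O(1)$ there, and $r=Y/X$ lies in a fixed compact subset of the right half-plane.
The real-linear map $\xi\mapsto\re\xi+i\im(r\xi)$ has the positive eigenvalues $1$ and $\re r$.
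Hence $F/X$ lies in a fixed compact subset of $\C\setminus(-\infty,0]$.
This persists for small $\delta$, and we conclude by Lemma \ref{L:arg}(i).
\end{proof}

\section{EIT with resistor networks}\label{S:eit}

\subsection{Problem formulation}

Divide $\T$ into the arcs $E_j=\{p_je^{it/n}:|t|<\pi/2\}$. Their endpoints $e_j$ are the roots of $1+z^{2n}$.
The even arcs are perfectly conducting electrodes and the odd arcs are insulated; this is the {\it shunt model}.
The data are the symmetric matrix $L_n=L_n(\sigma)$ which maps electrode voltages to electrode currents:
\[
U\cdot L_nU=\min\Big\{\int_\D\sigma|\nabla u|^2\ :\ u\in H^1(\D),\ u=U_j\text{ on }E_{2j}\text{ for all }j\Big\}.
\]
A measured matrix can be symmetrized and projected so that its rows sum to zero, without increasing the error in the operator norm.
We therefore call $\widetilde L_n$ a {\it $c$-measurement} if it is symmetric, has zero row sums, and $\|\widetilde L_n-L_n\|\le e^{-cn}$. Put
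\[
c_*=\frac{4\mathsf G}{\pi}=1.166\ldots,\qquad \mathsf G=\int_0^{\pi/4}\log\cot t\,dt .
\]

\begin{theorem}[noise threshold]\label{T:noise}
Let $\sigma$ satisfy \eqref{sigma}.
\begin{itemize}
\item[(i)] For all $n$, each tiling carries unique positive conductances with response matrix $L_n$. If $c>c_*$ and $n$ is large, the same holds for every $c$-measurement.
\item[(ii)] If $c<c_*$ and $n$ is large, some $c$-measurement is not the response matrix of any planar network.
\end{itemize}
\end{theorem}

The main result says that the fitted network sees the interior of the body at the vertices of its tiling.

\begin{theorem}[universal grid]\label{T:main}
Let $\sigma$ satisfy \eqref{sigma} and let $c>c_*$.
For each large $n$ take any tiling and any $c$-measurement $\widetilde L_n$, and consider the network with response matrix $\widetilde L_n$.
Given $\psi\in C(\T,\R)$, let $u$ solve $\divv(\sigma\nabla u)=0$ in $\D$ with $u=\psi$ on $\T$, and let $u_n$ be the network potential with $u_n(p_{2j})=\psi(p_{2j})$. Then
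\[
\max_{b\ \mathrm{black}}|u_n(b)-u(b)|\to0\qquad\text{as }n\to\infty .
\]
If $\psi$ is real-analytic and the stream functions are normalized by $v_n(p_1)=v(1)=0$, then also
\[
\max_{w\ \mathrm{white}}|v_n(w)-v(w)|\to0 .
\]
\end{theorem}

\subsection{Solutions of the electrode model}

Let $W_n$ be the space of $\sigma$-holomorphic $F\in H^1(\D)$ such that $\re F$ is a constant $y_j$ on each even arc $E_j$ and $\im F$ is a constant $y_j$ on each odd arc.
It has real dimension $n+1$, and $L_n$ maps $(y_{2j})$ to $(y_{2j+1}-y_{2j-1})$. For $F\in W_n$ put
\[
A_F(z)=zF'(z)\sqrt{1+z^{2n}},\qquad r_0<|z|<1 .
\]
The boundary conditions say exactly that $z^{-n/2}A_F$ is real on each arc.
By reflection, $A_F$ extends holomorphically to $\A$ with $A_F=z^nA_F^*$. The points $e_j$ are removable because $A_F$ is square integrable near them.
In particular $F$ is continuous on $\Db$.
Up to a unimodular factor, the increment of $F$ along $E_j$ is
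\begin{equation}\label{incr0}
\int_{E_j}\frac{z^{-n/2}A_F(z)}{\sqrt{|2\cos n\theta|}}\,d\theta,\qquad z=e^{i\theta}.
\end{equation}
So $A_F$ has a zero in $E_j$ whenever this increment vanishes.

Let $\Pi_j\zeta=i\im\zeta$ for even $j$ and $\Pi_j\zeta=\re\zeta$ for odd $j$.
On $E_j$ we have $z^n=(-1)^je^{it}$ and $\sqrt{1+z^{2n}}=e^{it/2}\sqrt{2\cos t}$. Hence, if $A_F=a+z^na^*$,
\begin{equation}\label{incr}
\int_{E_j}dF=\Pi_j\Big(\frac in\int_{-\pi/2}^{\pi/2}\frac{2a(p_je^{it/n})\,e^{-it/2}}{\sqrt{2\cos t}}\,dt\Big).
\end{equation}
The left side is $i(y_{j+1}-y_{j-1})$ for even $j$ and $y_{j+1}-y_{j-1}$ for odd $j$.
For sampled data $y_j=S_j(g)$, the same expression equals $\Pi_j(g(p_{j+1})-g(p_{j-1}))$.
We shall use Cauchy's beta integral
\begin{equation}\label{J}
J(\kappa):=\int_{-\pi/2}^{\pi/2}\frac{2e^{i(\kappa-1/2)t}}{\sqrt{2\cos t}}\,dt=\frac{2\pi^{3/2}}{\Gamma(\frac{1+\kappa}2)\Gamma(1-\frac\kappa2)},
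\end{equation}
which has no zeros for $-1<\re\kappa<2$.

The next lemma shows that, on the exponential scale, solutions with the maximal number of boundary zeros do not feel the conductivity.

\begin{lemma}\label{L:zeros}
If $F\in W_n$ is nonconstant, then $A_F$ has at most $n-2$ zeros in $\A$, counted with multiplicity.
If $F_n\in W_n$ are nonconstant and $A_{F_n}$ vanishes at $n-2$ distinct points $\beta_i\in\T$, then after multiplying $F_n$ by positive constants
\begin{equation}\label{prod}
\frac1n\log\frac{|A_{F_n}(z)|}{\prod_i|z-\beta_i|}\to0\quad\text{locally uniformly in }\A .
\end{equation}
\end{lemma}
\begin{proof}
Write $F=\F\circ h$ and $Q(\zeta)=\F'(\zeta)^2\prod_j(\zeta-h(e_j))$. Then
\begin{equation}\label{AQ}
A_F(z)^2=z^2h'(z)^2\,Q(h(z))\prod_j\frac{z-e_j}{h(z)-h(e_j)},
\end{equation}
so $Q$ is holomorphic near $\Db$.
The function $(\zeta\F')^2$ is real on $\T$. By reflection it is rational, with poles only at the $h(e_j)$ and with a zero of order at least two at infinity.
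Thus $Q$ is a polynomial of degree at most $2n-4$, which proves the first claim.

In the second situation, $Q$ is a multiple of $\prod_i(\zeta-h_n(\beta_i))^2$.
Put $\nu_n=\frac1n(\sum_i\delta_{\beta_i}-\frac12\sum_j\delta_{e_j})$.
After normalization, $\F_n'$ is a unimodular constant times $e^{n\Psi_n}$, where
\[
\Psi_n(\zeta)=\int_\T\log\big(1-\zeta\,\overline{h_n(s)}\big)\,d\nu_n(s).
\]
By \eqref{AQ}, the left side of \eqref{prod} equals
\[
\int_\T\log\Big|\frac{h_n(z)-h_n(s)}{z-s}\Big|\,d\nu_n(s)+o(1).
\]
We may pass to a subsequence with $\nu_n\rightharpoonup\nu$, $h_n\to h$ and $\Psi_n\to\Psi$.
If $\nu=0$, we are done. Otherwise it suffices to show that $h$ is the identity.

The measure $\nu\neq0$ is real and has mass zero, so $\Psi$ is nonconstant.
Let $\Psi'(\zeta_0)\ne0$.
Use $\xi=\Psi_n(\zeta)$ as a coordinate on a fixed neighbourhood of $\zeta_0$, and integrate $d\F_n$ along segments starting at a fixed point to the left of $\Psi(\zeta_0)$ in the $\xi$-plane.
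One integration by parts gives constants $C_n$ with
\[
\F_n-C_n=\frac{\F_n'}{n\Psi_n'}\,(1+O(1/n))
\]
on a smaller fixed neighbourhood.
Thus $F_n-C_n=e^{n\phi_n}$ near $h^{-1}(\zeta_0)$, where $\phi_n\to\Psi\circ h$ uniformly and $\phi_n$ is bounded in $W^{1,2}$.
By Lemma \ref{L:avg}, $\Psi\circ h$ is holomorphic there.
So $h$ is conformal in $\D$ off a discrete set, hence everywhere. As it fixes $0$ and $1$, it is the identity.
\end{proof}

The constant $c_*$ enters through an elementary inequality.
For a real density $\rho$ put $V_\rho(z)=\int_0^{2\pi}\log|z-e^{it}|\,\rho(t)\,dt$. Then
\begin{equation}\label{osc}
|\rho|\le\tfrac1{2\pi}\quad\Longrightarrow\quad V_\rho(z)-V_\rho(z')\le c_*\quad\text{for } z,z'\in\T .
\end{equation}
Indeed, by rotation we may take $\{z,z'\}=\{e^{\pm i\beta}\}$ with $0\le\beta\le\pi/2$.
The integral of $\big|\log|z-e^{it}|-\log|z'-e^{it}|\big|$ over $t$ vanishes at $\beta=0$ and has $\beta$-derivative $4\log\cot(\beta/2)\geq0$. So it is at most $8\mathsf G$.
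Equality holds in \eqref{osc} when $z'=-z$ and $\rho=\pm\frac1{2\pi}$ on the half circles centred at $z'$ and $z$, respectively.

\begin{proof}[Proof of Theorem \ref{T:noise}]
{\it Step 1: the homogeneous medium.}
We show that $L_n(1)$ is the response matrix of the isoradial conductances $\gamma^0_\diamond=|w_+-w_-|/|b_+-b_-|$.
The matrix $L_n(1)$ was computed in \cite{BW}; see also \cite{In} for its role in layered networks.

For $\sigma=1$, $\alpha\in\C$ and $1\le m<n$, the function $\alpha z^m+\bar\alpha z^{n-m}$ is $A_F$ for some $F\in W_n$.
By \eqref{incr}, the data of $F$ have the same increments as a positive multiple of $S_j(\alpha z^m)$.
So $S_j(\alpha z^m)$ are Cauchy data for $L_n(1)$.

On the tiling, consider the discrete exponential \cite{Ke,Me}, defined for small $\lambda$ by $H(x+\omega)=H(x)\frac{1+\lambda\omega}{1-\lambda\omega}$ along each edge $\omega$.
Its difference quotients along the two diagonals of any rhombus agree, so $(\re H,\im H)$ solves \eqref{CR} for $\gamma^0$.
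Suitably normalized, it has the boundary values
\[
H(p_j)=\prod_{l=0}^{n-1}\big(1-\lambda(p_1-1)p_1^l\,p_j\big).
\]
By the $q$-binomial theorem, the coefficient of $\lambda^m$ is a nonzero constant times $p_j^m$.
So $S_j(\alpha z^m)$ are also Cauchy data for $\gamma^0$, and the two matrices coincide. We record that
\begin{equation}\label{L0}
L_n(1)\text{ is circulant with eigenvalues }2\sin(\pi m/n),\quad 0\le m<n .
\end{equation}

{\it Step 2: exact data.}
Let $P,Q$ be disjoint sets of $m$ consecutive electrodes each.
Suppose that voltages supported in $Q$ produce no current on $P$.
Then $A_F$ has a zero in each of the $n-m-1$ gaps between electrodes outside $Q$, and in each electrode of $P$.
These are $n-1$ zeros, so $F$ is constant and the voltages vanish.
Thus $L_n(P,Q)$ is invertible.
Deforming $\sigma$ linearly to $1$ and using Step 1, we see that these contiguous circular minors are positive.
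By Fekete's criterion, a matrix whose contiguous minors are positive has all its minors positive \cite{Pi}.
So all circular minors of $L_n$ are positive, and Theorem \ref{T:CIM} applies.

{\it Step 3: the size of the inverse.}
Fix an electrode $p\in P$. Let $U$ be the voltages supported in $Q$ which give current $1$ at $p$ and $0$ on the rest of $P$.
As above we find $n-2$ zeros $\beta_i$ of $A_F$, at most one in each arc, and there are no others.
Let $\rho$ be $\frac1{2\pi}$ on the arc spanned by $P$, $-\frac1{2\pi}$ on the arc spanned by $Q$, and $0$ elsewhere.
The zeros have asymptotic density $n(\frac1{2\pi}+\rho)$, and a constant density has zero potential on $\T$. Hence
\[
\frac1n\sum_i\log|z-\beta_i|\le V_\rho(z)+o(1)\quad\text{on }\T,
\]
with equality up to $o(1)$ on the middle half of each arc without a zero.
Indeed, for such $z$ the zeros within distance $\delta$ contribute $O(\delta\log\frac1\delta)+o(1)$, and the others form a Riemann sum.

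By \eqref{incr0} and \eqref{prod}, the increment of $F$ along $E_j$ is therefore at most $\exp n(V_\rho(p_j)-V_\rho(p)+o(1))$ in modulus, with equality on the arcs without a zero.
Here we have used that the electrode $p$ contains no zero and has increment of modulus $1$.
The errors are uniform in $P,Q,p$, since Lemma \ref{L:zeros} holds for arbitrary sequences.
By \eqref{osc},
\[
\|L_n(P,Q)^{-1}\|\le e^{(c_*+o(1))n}.
\]
If $c>c_*$, no contiguous circular minor can vanish on the segment from $L_n$ to a $c$-measurement. This proves (i).

For (ii), take $m=\lfloor n/2\rfloor$ and $p$ in the middle of $P$.
A gap in the middle of $Q$ contains no zero. By the equality case of \eqref{osc}, $|U_q|\ge e^{(c_*-o(1))n}$ for some $q\in Q$.
Subtract $s/U_q$ from the entries $(p,q)$ and $(q,p)$ of $L_n$, and correct the diagonal to keep zero row sums.
The circular minor of $(P,Q)$ is affine in $s$, positive at $s=0$ and zero at $s=1$.
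At $s=2$ it is negative, and we have a $c$-measurement which no planar network can produce.
\end{proof}

\subsection{Network solutions with a prescribed phase}

From now on we fix $c>c_*$, the tilings and the networks of Theorem \ref{T:main}.
Everything below applies equally along subsequences.

\begin{definition}
Let $\Phi$ be holomorphic near $\Db$.
A sequence of network solutions $F_n$ {\it has phase} $\Phi$ if, for large $n$, it has continuous logarithms on $\Pn$ with $\max_{\partial\Pn}|\frac1n\log F_n-\Phi|\to0$.
We denote by $\U$ the set of $\Phi$ such that $\Phi'\ne0$ on $\Db$ and the function $\kappa=z\Phi'$, restricted to $\T$, satisfies two conditions: $|\re\kappa|<\frac12$, and $\im\kappa$ has exactly two zeros, both simple.
\end{definition}

The bound on $\re\kappa$ says that the argument of $e^{n\Phi}$ turns by less than $\pi/2$ from one arc to the next.
The condition on $\im\kappa$ says that $\re\Phi|_\T$ has just two critical points, both nondegenerate.

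\begin{proposition}\label{P:phase}
Let $\Phi\in\U$, $x_n\in\Pn$ and $\alpha_n\in\T$. There are network solutions $F_n$ with phase $\Phi$ and $F_n(x_n)/\alpha_n>0$.
\end{proposition}
\begin{proof}
{\it Step 1: prescribing the zeros.}
For $\alpha\in\{1,i\}$ put $a_0=\alpha ze^{n\Phi}$ and $A_0=a_0+z^na_0^*$. On $\T$,
\[
z^{-n/2}A_0=2|a_0|\cos\big(\arg\alpha+\theta+n\im\Phi-n\theta/2\big).
\]
For large $n$ the argument of the cosine decreases strictly, by $(n-2)\pi$ in total.
So $A_0$ has $n-2$ simple zeros $\beta_i$ on $\T$, with asymptotic density $n(\frac1{2\pi}+\rho)$, where $\rho=-\frac1\pi\re\kappa$.
Comparing Fourier coefficients gives $V_\rho=\re(\Phi-\Phi(0))$ on $\Db$.
The function $\frac1n\log|z^na_0^*/a_0|$ vanishes on $\T$, and its radial derivative there tends to $1-2\re\kappa>0$.
Hence $A_0$ has no other zeros in a fixed annulus about $\T$, and $\frac1n\log|A_0|\to\re\Phi$ in the inner half of this annulus.

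Each condition $A_F(\beta_i)=0$ is one real linear equation, and $W_n$ has dimension $n-1$ modulo constants.
So some nonconstant $F\in W_n$ satisfies them all.
By Lemma \ref{L:zeros}, $A_F/A_0$ has no zeros or poles in the annulus, and it is real on $\T$.
After multiplying $F$ by a real constant, we have $A_F/A_0=e^{n\psi_n}$ with $\psi_n=\psi_n^*$, and by \eqref{prod} $\re\psi_n\to0$ on an inner circle.
By symmetry and the maximum principle, $\psi_n\to0$ near $\T$ with all its derivatives. Thus
\[
A_F=a+z^na^*,\qquad a=\alpha ze^{n\phi_n},\qquad\phi_n=\Phi+\psi_n .
\]

{\it Step 2: the Cauchy data.}
With $\kappa_n=z\phi_n'$, define on $\T$
\[
g=\frac{J(\kappa_n)}{2n\sin\pi\kappa_n}\,a .
\]
Then $|g|$ is comparable to $e^{n\re\phi_n}/n$.
We have $a(p_je^{it/n})=a(p_j)e^{i\kappa_n(p_j)t}(1+O(1/n))$ for $|t|\le\pi$, and likewise for $g$.
By \eqref{incr} and \eqref{J}, the numbers $d_j=y_j-S_j(g)$ satisfy
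\[
|d_{j+1}-d_{j-1}|\le C|g(p_j)|/n .
\]
Add a complex constant to $F$ so that $d_j=0$ at two consecutive points next to the minimum of $\re\phi_n|_\T$.
Now sum from there along the two arcs leading to the maximum.
On these arcs $\re\phi_n$ is increasing. For fixed $\delta>0$, the last $\delta n$ terms before $p_j$ contribute at most $C\delta|g(p_j)|$, and the earlier ones are exponentially small compared with $|g(p_j)|$.
Hence, uniformly in $j$,
\begin{equation}\label{data}
y_j=S_j(g)+o(|g(p_j)|).
\end{equation}
Let $F^\alpha$ be the network solution with the same $y_j$ for even $j$ and for $j=1$.
Its other data differ from $y_j$ by at most $Cne^{-cn}\max|g|$.
By \eqref{osc}, $\max|g|\le e^{(c_*+o(1))n}\min|g|$. So \eqref{data} holds for $F^\alpha$ too.

{\it Step 3: a pencil.}
The two functions $g$ satisfy $g^i=ie^{n\chi_n}g^1(1+o(1))$, where $\chi_n=\psi_n^i-\psi_n^1$ is real on $\T$ and tends to $0$ in $C^1(\T)$.
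For real $s,t$ with $s^2+t^2=1$, the solution $sF^1+tF^i$ therefore satisfies \eqref{data} with
\[
g=(s+ite^{n\chi_n})\,g^1,
\]
uniformly in $(s,t)$.
This function has winding number zero, because $\kappa/z$ has no zeros in $\Db$ and $\kappa J(\kappa)/\sin\pi\kappa$ has no zeros or poles for $|\re\kappa|<\frac12$.
Its logarithms $\zeta_j$ at the points $p_j$ satisfy
\[
\zeta_j=n\Phi(p_j)+o(n),\qquad \zeta_{j+1}-\zeta_j=i\pi\kappa(p_j)+o(1).
\]
By Lemma \ref{L:stair}, all the solutions $sF^1+tF^i$ have phase $\Phi$, uniformly in $(s,t)$, and none has a zero in $\Pn$.
So the real-linear map $(s,t)\mapsto sF^1(x_n)+tF^i(x_n)$ is bijective, and we can choose the argument of its value.
\end{proof}

\subsection{The position of a node}

The following lemma is the first step in the proof of the Kowalski--S\l odkowski theorem \cite{KS}, adapted to our setting. It is proved in Appendix 2.
Let $\Q_N$ denote the complex polynomials of degree at most $N$, and note that $\U\cap\Q_N$ is open in $\Q_N$.

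\begin{lemma}\label{L:KS}
If $\eta:\U\to\C$ satisfies $\eta(\Phi)-\eta(\Psi)\in(\Phi-\Psi)(\Db)$ for all $\Phi,\Psi\in\U$, then $\eta$ is holomorphic on each $\U\cap\Q_M$.
\end{lemma}

\begin{proposition}\label{P:pos}
There is an absolute constant $C_0>0$ with the following property.
Let $F_n$ have phase $\Phi(z)=az$ with $0<|a|\le\frac14$, and let $x_n\to x$ be midpoints of edges. Then
\[
\limsup_{n\to\infty}\Big|\frac1n\log F_n(x_n)-ax\Big|\le C_0|a|^2 .
\]
\end{proposition}
\begin{proof}
{\it Step 1: a holomorphic functional.}
By Lemma \ref{L:arg}(ii), if $G_n,G_n'$ have phases $\Phi,\Psi$ and $G_n(x_n)/G_n'(x_n)$ is real, then
\begin{equation}\label{range}
\operatorname{dist}\Big(\tfrac1n\log G_n(x_n)-\tfrac1n\log G_n'(x_n),\ (\Phi-\Psi)(\Db)\Big)\to0 .
\end{equation}
Indeed, the curve $(\Phi-\Psi)(\T)$ does not wind around any point outside $(\Phi-\Psi)(\Db)$.

For each $\Phi\in\U$, Proposition \ref{P:phase} gives solutions $F_n^\Phi$ with phase $\Phi$ and $F_n^\Phi(x_n)/F_n(x_n)>0$.
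We apply \eqref{range} to any two of these, and to one of them together with the constants $F_n(x_n)/|F_n(x_n)|$, which have phase $0$.
A diagonal argument over a countable dense subset of $\U\subset C(\Db)$ shows that every subsequence has a further subsequence along which
\[
\eta(\Phi)=\lim\tfrac1n\log F_n^\Phi(x_n)
\]
exists for all $\Phi\in\U$.
The limit satisfies $\eta(\Phi)\in\Phi(\Db)$ and the hypothesis of Lemma \ref{L:KS}.

Consider the phases
\[
\Phi_\lambda(z)=\frac2\pi\sum_{l\ge0}\frac{(-1)^l(\lambda z)^{2l+1}}{(2l+1)^2},\qquad z\Phi_\lambda'(z)=\frac2\pi\arctan(\lambda z),\qquad0<|\lambda|<1 .
\]
They belong to $\U$. So do their Taylor polynomials of high degree, locally uniformly in $\lambda$.
By Lemma \ref{L:KS} and the Lipschitz continuity of $\eta$, the function $\lambda\mapsto\eta(\Phi_\lambda)$ is holomorphic.
It is bounded by $|\lambda|$, so the Schwarz lemma gives a number $\eta_1$ with
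\begin{equation}\label{schwarz}
|\eta(\Phi_\lambda)-\eta_1\lambda|\le2|\lambda|^2 .
\end{equation}

{\it Step 2: the values near $|\lambda|=1$.}
Let $\lambda=re^{it}$, and measure height in the plane by $\im(e^{it}z)$.
We exclude the countably many $t$ for which some edge of some tiling is horizontal.
There is a function $d_t$ on the vertices which increases by $1$ along each upward edge, because these increments sum to zero around every rhombus.
Normalize it by $d_t(1)+d_t(-1)=0$.
By the central symmetry of $\partial\Pn$, it equals $\pm n/2$ at the top and bottom vertices $p^\pm$ of $\Pn$.

Let $F=F_n^{\Phi_\lambda}$. Adding a tiny constant, we may assume that its potential and stream function vanish at no vertex.
On the star of a black vertex $b$, $F$ stays in the open right or left half-plane. So $\im\log F$ is there within less than $\pi/2$ of a number $H(b)\in\pi\Z$.
In the same way we get $H(w)\in\frac\pi2+\pi\Z$ at the white vertices.
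Adjacent stars meet, so $H$ changes by $\pm\pi/2$ along every edge.
Therefore $H-\frac\pi2d_t$ does not increase along upward edges.

Since $\Pn$ is convex and the angles of a rhombus are less than $\pi$, every vertex other than $p^+$ has an upward edge, and every vertex other than $p^-$ has a downward edge.
Hence, at every vertex,
\[
H(p^+)-\frac{n\pi}4\le H-\frac\pi2d_t\le H(p^-)+\frac{n\pi}4 .
\]
Now $p^\pm\to\pm ie^{-it}$, so $H(p^\pm)/n\to\pm m(r)$, where
\[
m(r)=\frac2\pi\sum_{l\ge0}\frac{r^{2l+1}}{(2l+1)^2}\longrightarrow\frac\pi4\quad\text{as }r\to1 .
\]
If $b_n$ is the black endpoint of the edge containing $x_n$, we obtain
\begin{equation}\label{frozen}
\limsup_{n\to\infty}\Big|\im\eta(\Phi_{re^{it}})-\frac\pi{2n}d_t(b_n)\Big|\le\frac\pi4-m(r).
\end{equation}

{\it Step 3: the first Fourier coefficient.}
Along an edge $\omega$, $d_t$ changes by $\operatorname{sign}\im(e^{it}\omega)$. The coefficient of $e^{it}$ in this function of $t$ is $2\omega/(i\pi\ell_n)$, which is linear in $\omega$.
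Summing along paths from $1$ and from $-1$, we find that the coefficient of $e^{it}$ in $\frac\pi{2n}d_t(b_n)$ is $b_n/(in\ell_n)$. It tends to $x/(i\pi)$.
The corresponding coefficient of $\im\eta(\Phi_{re^{it}})$ is $r\eta_1/(2i)$.
Since $|d_t|\le n/2$, we can integrate \eqref{frozen} in $t$ by Fatou's lemma. Letting $r\to1$ gives
\[
\eta_1=\frac2\pi\,x .
\]
Finally take $\lambda=\pi a/2$, so that $|\Phi_\lambda(z)-az|\le C|a|^3$ on $\Db$.
The claim follows from \eqref{schwarz} and from \eqref{range} applied to $F_n$ and $F_n^{\Phi_\lambda}$.
\end{proof}

\subsection{Convergence of the potentials}

We first construct a linear map from continuum solutions to network solutions.
Let $f$ be $\sigma$-holomorphic near $\{|z|\le1/r_1\}$, where $r_0<r_1<1$ is fixed. Put
\[
a=zf',\qquad N=\frac{a+z^na^*}{\sqrt{1+z^{2n}}}-a,\qquad g(re^{i\theta})=f(re^{i\theta})+\int_{r_1}^rN(se^{i\theta})\frac{ds}s\quad(r_1\le r\le1),
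\]
and $g=f$ for $|z|\le r_1$.
Let $\mathsf P_nf$ be the network solution with $y_j=S_j(g)$ for even $j$ and for $j=1$.
Its potential depends only on $\re f$ and its stream function only on $\im f$, linearly and continuously for the uniform norm on a slightly larger disk.

\begin{lemma}\label{L:transfer}
Let $M$ be the maximum of $|f|+|f'|$ on $r_1\le|z|\le1/r_1$. The Cauchy data of $\mathsf P_nf$ satisfy
\[
|y_j-S_j(f)|\le\int_{r_1}^1\big(|a(sp_j)|+|a(p_j/s)|\big)s^{n-1}ds+Cn^2(r_1^n+e^{-cn})M .
\]
\end{lemma}
\begin{proof}
On the ray through $p_j$ we have $1+z^{2n}=1+|z|^{2n}$, so the integral bounds $|g(p_j)-f(p_j)|$.
It remains to compare $y_j$ with $S_j(g)$.
For $r_1<|z|<1$,
\[
dg=\frac{a+z^na^*}{\sqrt{1+z^{2n}}}\,\frac{dz}z-iN(r_1e^{i\theta})\,d\theta,\qquad|N(r_1e^{i\theta})|\le CMr_1^n .
\]
Hence $\re g$ on the even arcs and $\im g$ on the odd arcs differ from $S_j(g)$ by $O(Mr_1^n)$.

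Let $G\in W_n$ have voltage $1$ on $E_{2l}$ and $0$ on the other electrodes.
By \eqref{L0} and the inequality $L_n\le\overline\sigma L_n(1)$, we have $\|\nabla G\|_{L^2}\le C$.
So $|A_G|\le Cn$ on $|z|=1-1/n$. By reflection and the maximum principle the same holds on $\T$, and thus $\int_\T|dG|\le Cn$.
Stokes' theorem gives $\im\int_\T g\,dG=O(Mr_1^n)$.
On the other hand, with $U=(S_{2j}(g))_j$,
\[
\im\int_\T g\,dG=(L_nU)_l+S_{2l-1}(g)-S_{2l+1}(g)+O(nMr_1^n).
\]
Replace $L_n$ by $\widetilde L_n$ and sum over $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
{\it Step 1: frequencies up to $\eps n$.}
Let $\eps>0$ be small, $|k|\le\eps n$ and $f=f_{\alpha,k}$.
By Theorem \ref{T:AP}(i) and Cauchy's estimate, on $r_1\le|z|\le1/r_1$ we have
\[
|f'/f|\le C|k|,\qquad e^{-C|k|}\le|f|\le e^{C|k|}.
\]
In particular $|a(s^{\pm1}p_j)|\le C|k|s^{-C|k|}|f(p_j)|$.
By Lemma \ref{L:transfer}, the solution $F_{\alpha,k}=\mathsf P_nf$ has data $S_j(f)+O(\eps)|f(p_j)|$ for large $n$.
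Also $f(p_{j\pm1})/f(p_j)=1+O(\eps)$.
So $|F_{\alpha,k}/f(p_j)-1|\le\frac12$ on the boundary half-edges at $p_j$.
By Lemma \ref{L:arg}(i),
\[
F_{\alpha,k}=\alpha e^{\Lambda_{\alpha,k}}\quad\text{on }\Pn,
\]
where $\Lambda$ is jointly continuous, $\Lambda_{\alpha,0}=0$, and $|\Lambda_{\alpha,k}-ik\varphi_{\alpha,k}(p_j)|\le1$ on those half-edges.

If $|k_n|=\eps n$ and $k_n/n\to k_\infty$, then $F_{\alpha_n,k_n}$ has phase $ik_\infty z$ for any $\alpha_n\in\T$, by Theorem \ref{T:AP}(i).
Proposition \ref{P:pos} and compactness give
\begin{equation}\label{high}
|\Lambda_{\alpha,k}(x)-ikx|\le(C_0\eps+o(1))|k|\qquad\text{for }|k|=\eps n,
\end{equation}
uniformly in $\alpha$, in $k$ and in the midpoints $x$ of edges.

{\it Step 2: the complex potential at a node.}
Fix a black vertex $b$ and the midpoint $x$ of an edge at $b$.
By the Hahn--Banach theorem, the potential of $\mathsf P_nf$ at $b$ equals $\int\re f\,d\nu$ for a real measure $\nu$ with compact support.
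Put $U_b(k)=\int u_k\,d\nu$. Then
\[
\re F_{\alpha,k}(x)=\re(\alpha U_b(k)),\qquad U_b(0)=1,\qquad\partial_{\bar k}U_b=\tau\overline{U_b}.
\]
For $|k|\le\eps n$, the real-linear map $\alpha\mapsto F_{\alpha,k}(x)$ is bijective, so it is real for some $\alpha\in\T$. It follows that
\[
0<\min_\alpha|F_{\alpha,k}(x)|\le|U_b(k)|\le\max_\alpha|F_{\alpha,k}(x)| .
\]
Define $\log U_b$ by continuity from $k=0$.
For $\alpha=\overline{U_b}/|U_b|$ we have $\re F_{\alpha,k}(x)>0$. So the continuous function $\im(\Lambda_{\alpha,k}(x)-\log U_b(k))$ stays in $(-\pi/2,\pi/2)$. Therefore
\[
|\log U_b(k)-ikx|\le2\max_\alpha|\Lambda_{\alpha,k}(x)-ikx|+\pi/2 .
\]
The same argument applied to $\alpha\mapsto f_{\alpha,k}(z)$ shows that $u_k(z)\neq0$ and
\begin{equation}\label{logu}
|\log u_k(z)-ikz|\le2|k|\sup_{\alpha}|\varphi_{\alpha,k}(z)-z|+\pi/2\qquad(z,k\in\C).
\end{equation}

{\it Step 3: descent to fixed frequencies.}
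Here we follow the degree argument of \cite[Section 8]{AP}.
Let $|z-b|\ge3C_0\eps$, and put $D(k)=\log U_b(k)-\log u_k(z)$.
By \eqref{high}, \eqref{logu} and Theorem \ref{T:AP}(i), for $n$ large independently of $b$ and $z$,
\[
|D(k)-ik(b-z)|<|k|\,|b-z|\qquad\text{on }|k|=\eps n .
\]
So $D$ has winding number $1$ on this circle. Inside it,
\[
|\partial_{\bar k}D|=|\tau|\,\big|e^{-2i\im\log U_b}-e^{-2i\im\log u_k(z)}\big|\le2|\tau|\,|D| .
\]
By the similarity principle, $D$ is a holomorphic function times a continuous nonvanishing one.
Since $D(0)=0$, it has no other zero in the disk $|k|\le\eps n$.

Now fix $k\ne0$.
By \eqref{logu}, the continuous map $z\mapsto\log u_k(z)$ is $ikz+O(1)$, so it is onto $\C$.
Thus $\log U_b(k)=\log u_k(z)$ for some $z$, and for large $n$ we must have $|z-b|<3C_0\eps$.
As $\eps$ is arbitrary and $u_k$ is continuous,
\[
\max_b|U_b(k)-u_k(b)|\to0 .
\]
So the potential of $\mathsf P_nf_{\alpha,k}$ converges uniformly to $\re f_{\alpha,k}$.
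Lemma \ref{L:dense} and the maximum principles for the network and for the continuum give the first assertion.

{\it Step 4: stream functions.}
Steps 2 and 3 apply in the same way at the white vertices, with $-iF_{i\alpha,k}$ in place of $F_{\alpha,k}$ and $1/\sigma$ in place of $\sigma$.
Hence the stream function of $\mathsf P_nf_{\alpha,k}$ converges uniformly to $\im f_{\alpha,k}$.
By Lemma \ref{L:dense} for $1/\sigma$ and the maximum principle, it suffices to prove that $v_n-v\to0$ uniformly at the points $p_{2j+1}$.

As $\psi$ is analytic, $f=u+iv$ extends beyond $\Db$.
With $r_1$ close to $1$, Lemma \ref{L:transfer} shows that $\mathsf P_nf$ has data $S_j(f)+O(1/n)$.
So the solution $(u_n,v_n)-\mathsf P_nf$ has voltages $U$ with $|U|^2=O(1/n)$, and its stream function is $O(1/n)$ at $p_1$.
The boundary increments of this stream function are $\widetilde L_nU\cdot\mathbf 1_I$, where $I$ is a set of consecutive electrodes.
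By \eqref{L0}, $L_n(1)^2$ is the Laplacian of the $n$-cycle, so $L_n(1)\mathbf 1_I\cdot\mathbf 1_I\le\sqrt{2n}$.
The Cauchy--Schwarz inequality and $L_n\le\overline\sigma L_n(1)$ give $|\widetilde L_nU\cdot\mathbf 1_I|\le Cn^{-1/4}$, which completes the proof.
\end{proof}

\section{Reconstruction of conductivities and inclusions}\label{S:rec}

The method of \cite{BDG} compares the fitted conductances $\gamma$ with those of the homogeneous medium, which here are the isoradial conductances $\gamma^0$.
We show that a locally averaged comparison converges to $\sigma$.
Let $u_n$ be the network potential for $\psi=\cos\theta$, and let $z_\diamond$ be the centre of $\diamond$.
Fix a nonnegative $\chi\in C_c^\infty(\D)$ with integral $1$. For $|z|<1-\eps$ define
\[
\xi_\diamond=\eps^{-2}\chi\Big(\frac{z_\diamond-z}\eps\Big)\big(u_n(b_+)-u_n(b_-)\big)(b_+-b_-),\qquad
\sigma_{n,\eps}(z)=\frac{\big|\sum_\diamond\gamma_\diamond\,\xi_\diamond\big|}{\big|\sum_\diamond\gamma_\diamond^0\,\xi_\diamond\big|} .
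\]
Put $\sigma_{n,\eps}=1$ wherever this is undefined.
The function $\sigma_{n,\eps}$ is computed from $\widetilde L_n$ alone, without iteration and without knowledge of $\underline\sigma$, $\overline\sigma$ or $r_0$.

\begin{corollary}\label{C:rec}
Under the assumptions of Theorem \ref{T:main},
\[
\lim_{\eps\to0}\lim_{n\to\infty}\sigma_{n,\eps}(z)=\sigma(z)\quad\text{for a.e. }z\in\D .
\]
In particular, let $\sigma=\sigma_1\ne1$ on a measurable set $\Omega\Subset\D$ and $\sigma=1$ elsewhere. Then the sets $\Omega_{n,\eps}=\{|\sigma_{n,\eps}-\sigma_1|<|\sigma_{n,\eps}-1|\}$ satisfy
\[
\lim_{\eps\to0}\limsup_{n\to\infty}|\Omega_{n,\eps}\,\triangle\,\Omega|=0 .
\]
\end{corollary}
\begin{proof}
Let $\phi\in C_c^\infty(\D)$.
The black diagonals around an interior white vertex $w$ bound a polygon $D_w$ of diameter $O(1/n)$. For large $n$ these polygons tile a neighbourhood of the support of $\phi$.
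The midpoint rule has error $O(n^{-3})$ on each of the $O(n^2)$ diagonals. So \eqref{CR} and Theorem \ref{T:main} give
\[
\sum_\diamond\phi(z_\diamond)\gamma_\diamond\big(u_n(b_+)-u_n(b_-)\big)(b_+-b_-)=\sum_wv_n(w)\int_{\partial D_w}\phi\,dz+O(1/n)\longrightarrow2i\int_\D v\,\db\phi .
\]
The limit equals $\int_\D\phi\,\sigma(u_x+iu_y)$.
For $\gamma^0$ we use the identity $\gamma^0_\diamond(b_+-b_-)=-i(w_+-w_-)$ and group the terms by black vertices. The limit is then $\int_\D\phi\,(u_x+iu_y)$.
The first claim follows at the common Lebesgue points of $\nabla u$ and $\sigma\nabla u$ where $\nabla u\ne0$.
The second follows from Fatou's lemma and dominated convergence.
\end{proof}

Thus the reconstruction error used in \cite{ALS} tends to zero for every measurable inclusion of positive area.
By Theorem \ref{T:noise}, at noise level $\delta$ one may take $n=\lfloor c^{-1}\log(1/\delta)\rfloor$ electrodes for any fixed $c>c_*$, and $c_*$ cannot be lowered.

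\begin{remark}
By conformal invariance the results hold in any smooth simply connected domain, with the electrodes and the tiling transported by a Riemann map.
The proof gives no rate of convergence.
It does not show that the individual ratios $\gamma_\diamond/\gamma^0_\diamond$ converge, only their weighted averages $\sigma_{n,\eps}$.
It also uses the equal size of electrodes and gaps, and we have not treated other layouts, point electrodes or contact impedances.
\end{remark}

\section{Appendix 1: the discrete argument principle}

\begin{proof}[Proof of Lemma \ref{L:arg}]
Let $D$ be a network solution which vanishes at a point $x$ of an inner rectangle.
Join the rhombus of $x$ to the boundary by a chain of rhombi with common edges. Consecutive inner rectangles share a corner.
As long as $D$ is constant on them, it vanishes on them.
So $x$ is connected within $\{D=0\}$ either to $\partial\Pn$ or to a point $x'$ of an inner rectangle on which $D$ is injective.

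In the second case, choose $x''$ in this rectangle close to $x'$, such that the real and imaginary parts of $\delta=D(x'')$ differ from all values of the potential and of the stream function of $D$.
Then $D-\delta$ has no zeros in the stars. Its zeros, which include $x''$, lie inside rectangles where $D$ is injective. They are therefore finite in number and have index $+1$.

(i) Suppose that $F$ has a zero.
The image of a star is the union of the images of the adjacent sides of inner rectangles, so $F$ has a zero in an inner rectangle.
Apply the above with $D=F$. The first case is excluded, so $F-\delta$ has positive winding number on $\partial\Pn$ for arbitrarily small $\delta$.
This contradicts the existence of a logarithm on $\partial\Pn$.

(ii) Let $\zeta=\log F(x)-\log G(x)$. As $e^\zeta$ is real, $D=F-e^\zeta G$ is a network solution, and it vanishes at $x$.
The function $\log F-\log G$ is constant on connected subsets of $\{D=0\}$.
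In the first case, the boundary curve thus passes through $\zeta$.
In the second case, $\log(F-\delta)-\log G-\zeta$ vanishes at $x''$.
All its zeros are zeros of $D-\delta$, and have the same index $+1$.
So it has positive winding number on $\partial\Pn$, and we let $\delta\to0$.
\end{proof}

\section{Appendix 2: proofs of Lemmas \ref{L:dense} and \ref{L:KS}}

\begin{proof}[Proof of Lemma \ref{L:dense}]
Let $\nu$ be a real measure on $\T$ which annihilates all $\re f_{\alpha,k}$. Taking $k=0$ shows that it has mass zero.
Let $\omega$ solve $\divv(\sigma\nabla\omega)=\nu$ in $\C$ and be bounded at infinity. Such a solution is obtained by adding a finite energy correction to the logarithmic potential of $\nu$.
If $r>1$ and $f$ is $\sigma$-holomorphic near $\{|z|\le r\}$, Green's formula gives
\begin{equation}\label{green}
\int\re f\,d\nu=2\im\int_{|z|=r}f\,\partial\omega\,dz .
\end{equation}
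Suppose that $\partial\omega=a_mz^{-m-1}+O(z^{-m-2})$ at infinity, with $a_m\ne0$.
For $|k|\le1$, the functions $\bar\alpha e^{-ikz}f_{\alpha,k}$ are holomorphic for $|z|>1$, equal to $1$ at infinity, and uniformly bounded on $|z|=2$. Hence
\[
\int_{|z|=2}f_{\alpha,k}\,\partial\omega\,dz=2\pi i\,\alpha a_m\frac{(ik)^m}{m!}+O(|k|^{m+1}).
\]
For small $k$ and suitable $\alpha$ this is not real, a contradiction.
So $\omega$ is constant outside $\Db$.
Solutions whose boundary values are trigonometric polynomials extend beyond $\Db$. By \eqref{green}, $\nu$ annihilates them, so $\nu=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:KS}]
We first show that a real-linear functional $\ell$ on the disk algebra with $\ell(g)\in g(\Db)$ for all $g$ is complex-linear.
Write $\ell=\ell_1+\overline{\ell_2}$ with $\ell_1,\ell_2$ complex-linear. Then $\ell_1(1)=1$ and $\ell_2(1)=0$.
Since $\ell(\alpha e^{kg})\ne0$ for all $\alpha\in\T$ and $k\in\C$, we have $|\ell_2(e^{kg})|\ne|\ell_1(e^{kg})|$.
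By continuity in $k$, the quotient $\ell_2(e^{kg})/\ell_1(e^{kg})$ is an entire function bounded by $1$.
It vanishes at $k=0$, hence identically. Differentiating at $k=0$ gives $\ell_2(g)=0$.

Fix $p\in\Q_M$. For $N\ge M$, let $\eps_N$ be the supremum of $|\ell(ip)-i\ell(p)|$ over the real-linear $\ell$ on $\Q_N$ which satisfy $\ell(g)\in g(\Db)$ for all $g\in\Q_N$.
Such functionals have norm at most $1$. By a diagonal argument and the first paragraph, $\eps_N\to0$.

The function $\eta$ is Lipschitz on $\U\cap\Q_N$, so it is differentiable almost everywhere. Its differentials are functionals of the kind just considered.
Hence the mollifications of $\eta$ in $\Q_N$ satisfy $|\partial_{ip}\eta-i\partial_p\eta|\le\eps_N$ wherever they are defined.
They converge locally uniformly, so $\eta$ satisfies the same bound on $\U\cap\Q_M$ in the sense of distributions.
Letting $N\to\infty$ gives the Cauchy--Riemann equations.
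\end{proof}

\end{document}
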